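# A universality theorem for the combinatorial Grassmannians of a vector configuration

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $4\le k<r$, every finite polyhedron is a homotopy retract of the space of rank $k$ quotients of some realizable oriented matroid of rank $r$. In particular, the extension space conjecture fails in every rank at least five. The proof combines locally acyclic orientations with general position for lines.

## 1. Introduction

The formula of Gelfand and MacPherson for the Pontrjagin classes [GM] (see also [AA]) replaces the Grassmannian of 2-planes in a tangent space by the poset of rank 2 quotients of an oriented matroid. Babson [B] proved that this poset has the right homotopy type. To carry more of differential topology over to combinatorics, one would like the same for planes of every dimension. MacPherson [M] and Mnëv and Ziegler [MZ] conjectured that if $M$ is realizable of rank $r$, then the poset $\Gamma(k,M)$ of its rank $k$ quotients is homotopy equivalent to the Grassmannian of $k$-planes in $\mathbb R^r$. The case $k=r-1$ corresponds to the extension space conjecture of Sturmfels and Ziegler [SZ], who proved it for $r\le 3$.

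In this note we show that the conjecture fails for every pair $4\le k<r$, and that no restriction on the homotopy type can replace it: every finite polyhedron occurs as a retract. Thus $\Gamma(k,M)$ can have any number of components, any finitely presented group as a retract of a fundamental group, and any torsion in its homology.

Two ideas are involved. The first is a system of sign conditions that support one another in a cycle, so that none of them can be the first to change. The second is that a hyperplane can be bent at will along a family of lines lying almost inside it, provided the lines keep out of each other's way. In projective space of dimension at least three, they do.

The closest earlier result is due to Liu [L], who disproved the extension space conjecture by a probabilistic construction. His example has $k=r-1$, corank three and very large rank. Mnëv and Richter-Gebert [MR] had found disconnected extension spaces in rank four, for matroids that are not realizable. The self-supporting system used below is a locally acyclic orientation with no reversible edge, a device due to Santos [S].

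Two questions are not settled here. The method does not reach $k=3$, so rank four is the one remaining case of the extension space conjecture. It also says nothing about the case where $M$ is free, in which $\Gamma(k,M)$ is the MacPhersonian; for $k=3$ that case is the subject of Dobbins's paper [D].

## 2. Review of oriented matroids

Our reference is [BLSWZ]. An oriented matroid $N$ is a *quotient* of $M$ if every covector of $N$ is a covector of $M$. An oriented matroid of rank $k$ is determined by its chirotope $\chi$, a sign function on $k$-tuples of elements that is unique up to a global sign. We order signs by $0<+$ and $0<-$, and we order sign functions pointwise.

**Definition.** $\widetilde\Gamma(k,M)$ is the poset of chirotopes of rank $k$ quotients of $M$. The *combinatorial Grassmannian* $\Gamma(k,M)$ is its quotient by $\chi\mapsto-\chi$.

If $M$ is realized by vectors spanning $\mathbb R^r$, every surjection $\mathbb R^r\to\mathbb R^k$ gives a quotient. We call these quotients *linear*.

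Let $V$ be a real vector space of dimension $k+1$, and let $E$ be a finite family of linear forms spanning $V^*$. A *line* of $E$ is a two-dimensional intersection of kernels of forms in $E$. A *vertex* is a nonzero vector in a one-dimensional such intersection. Fix a determinant on $V^*$. For a $k$-tuple $B$ of forms, define $v_B\in V$ by $a(v_B)=\det(B,a)$ for all $a\in V^*$.

**Definition.** A *localization* of $E$ is a sign function $\sigma$ on the vertices which, on the vertices of each line, agrees with the sign of some linear function, possibly zero. We set $\sigma(0)=0$. The poset of nonzero localizations is the *extension space* of $E$.

By a theorem of Las Vergnas [BLSWZ, Theorem 7.1.8], localizations correspond to single-element extensions. If $\sigma\neq0$, contracting the new element gives a rank $k$ quotient with chirotope $B\mapsto\sigma(v_B)$. We need a converse.

**Proposition 1.** *Let $M$ be realized by a family $E$ in $\mathbb R^r$, and let $\chi\in\widetilde\Gamma(k,M)$. Let $E_0\subset E$ span a subspace $U$ of dimension $k+1$, and identify $U$ with $V^*$. Then there is a unique localization $\sigma$ of $E_0$, possibly zero, with $\sigma(v_B)=\chi(B)$ for all $k$-tuples $B$ in $E_0$.*

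*Proof.* Let $N$ be the quotient with chirotope $\chi$. Dependent sets of $M$ are dependent in $N$. If $B$ and $B'$ are bases of the same subspace, then the restriction of $N$ to $B\cup B'$ either has rank less than $k$ or equals the restriction of $M$. So $\sigma$ is well defined.

Let a line be cut out by an independent $(k-1)$-tuple $S$. The function $e\mapsto\chi(S,e)$ is a covector of $N$, hence of $M$. So it is the sign of a linear function on $\mathbb R^r$ vanishing on $S$. The map $e\mapsto v_{S,e}$ identifies $U/\langle S\rangle$ with the line, and every vertex of the line is a multiple of some $v_{S,e}$ with $e\in E_0$. Hence $\sigma$ is a localization. ∎

We give a finite poset $P$ the topology whose open sets are the upward closed sets. The sign function on $\mathbb R$ is then continuous, and continuous maps $f\le g$ into $P$ are homotopic. By McCord's theorem [Mc], the natural map from the order complex to $P$, which sends an open simplex to its largest vertex, is a weak homotopy equivalence. Homotopy statements about $P$ refer to its order complex.

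## 3. The theorem

**Theorem.** *Let $4\le k<r$, and let $K$ be a nonempty finite simplicial complex. There is a realizable oriented matroid $M$ of rank $r$, and a union $\mathcal C$ of connected components of $\Gamma(k,M)$, such that $\mathcal C$ contains no linear quotient and $K$ is a homotopy retract of $\mathcal C$. In particular, $\Gamma(k,M)$ is disconnected and has $K$ as a homotopy retract.*

**Corollary 1.** *For every $r\ge5$ and every such $K$, there is a realizable oriented matroid of rank $r$ whose extension space is disconnected and has $K$ as a homotopy retract.*

**Corollary 2.** *For every such $K$ there are a $d$-dimensional zonotope with $d+5$ generators, and a $d'$-dimensional polytope with $d'+6$ vertices, for which the poset of proper zonotopal tilings, respectively of proper polyhedral subdivisions, is disconnected and has $K$ as a homotopy retract. The triangulations of this polytope are not all connected by bistellar flips.*

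*Remark.* Azaola and Santos [AS] proved that the triangulations of $d'+4$ points in dimension $d'$ are always connected by flips.

We fix $k$, $r$ and $K$ from now on. The vertices of $K$ are $1,\dots,n$.

## 4. Construction of the complex

We first encode $K$ in a two-dimensional simplicial complex. An *arc* $ab$ is an oriented edge.

**Definition.** A *signing* of a simplicial complex is a real function $s$ on its arcs, with $s(ba)=-s(ab)$, such that for each triangle there is a function $f$ on its three vertices with $\operatorname{sign}s(ab)=\operatorname{sign}(f(b)-f(a))$ for its arcs $ab$.

We regard signs as the numbers $-1,0,1$ when convenient. On a triangle $abc$, a signing satisfies
$$
s(ab),\,s(bc)\ge0\ \Longrightarrow\ s(ac)\ge0,\ \text{ with equality only if } s(ab)=s(bc)=0. \tag{1}
$$

**Definition.** Let $t\ge3$ and $m=2^t-1$. The *lock* is the complex with vertex set $\mathbb Z/m$ and triangles $\{a,\,a+2^j,\,a+2^{j+1}\}$, for $a\in\mathbb Z/m$ and $j\in\mathbb Z/t$. Its *forward arcs* are the arcs $(a,a+2^j)$.

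Since $2^i+2^j\not\equiv0\pmod m$, every edge has exactly one forward orientation. Every edge lies in at least two triangles. The forward arcs order each triangle linearly, so the function equal to $\frac12$ on all of them is a signing.

**Proposition 2.** *A signing of the lock that is nonnegative on all forward arcs is either positive on all of them or identically zero.*

*Proof.* Suppose it vanishes on $(a,a+2^j)$. By (1), it vanishes on the two halves of this arc, which are forward arcs of step $2^{j-1}$. After $t$ halvings it vanishes on $2^t$ consecutive arcs of step $2^{j-t}=2^j$. These are all the arcs of that step. Further halvings reach all the other steps. ∎

A vertex of the lock has at most $2t$ neighbors, while there are $2^t-1$ vertices. So we can fix $t$ large enough that the lock has $2k+3$ forward arcs at mutual distance at least 3 in its 1-skeleton. We call one of them the *handle*, and group the others into $k+1$ *marked pairs*.

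Take disjoint arcs $y_1,\dots,y_n$, one for each vertex of $K$. A *clause* is a sequence of arcs $b_1,\dots,b_j$, each equal to some $y_i$ or its reverse, with distinct indices $i$. To *impose* the clause means to do the following.

- Complete the $b_\nu$ to a directed cycle. It starts at a new vertex $o$, runs through $b_1,\dots,b_j$ in order, passes through one new vertex between each $b_\nu$ and $b_{\nu+1}$, and returns to $o$. The new arcs of the cycle are called *connectors*.
- Fill the cycle with the fan of triangles having apex $o$.
- Attach a new copy of the lock to each connector, by identifying the handle with the connector.

We impose the clause $(y_i)_{i\in J}$ for each nonempty set $J$ of vertices that is not a simplex of $K$. We also impose, twice, the clause consisting of the reverses of all the $y_i$.

Choose a $(k+1)$-subset $T_0$ of $\{1,\dots,r\}$, and call the complex just built $\Delta_{T_0}$. For every other $(k+1)$-subset $T$, let $\Delta_T$ be a single lock. Let $\Delta$ be the disjoint union of all the $\Delta_T$. In every lock of $\Delta_T$, label the $k+1$ marked pairs by the $k+1$ subsets $B\subset T$ of size $k$. The complex $\Delta$ has two properties:

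**(P1)** Every edge lies in at least two triangles.

**(P2)** The arcs belonging to marked pairs are at mutual distance at least 3.

The first holds for the $y_i$ because the last clause was imposed twice. The second holds because a path can leave a lock only through an end of its handle.

For a signing $s$ of $\Delta$, put $I(s)=\{i:s(y_i)>0\}$.

**Proposition 3.** *(a) If $s$ is positive on the forward arcs of all locks, then $I(s)$ is a nonempty simplex of $K$.*

*(b) There are signings $s_x$, depending continuously on $x\in|K|$ and equal to $\frac12$ on all forward arcs, such that $I(s_x)$ is a face of the smallest simplex containing $x$.*

*Proof.* (a) Suppose $s$ is nonnegative on every arc of some clause. Going around the cycle, (1) shows that $s$ is positive on every arc leaving $o$. This is impossible, because the last connector points into $o$. So each clause has a negative arc. Hence $I(s)$ contains no nonsimplex, and it is not empty.

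(b) Let $x_i$ be the barycentric coordinates of $x$, and put $s_x(y_i)=x_i-\frac1{2n}$. Then each clause has a negative arc, and $I(s_x)$ is as stated. It remains to define $s_x$ on the diagonals of each fan.

List the values of $s_x$ around the cycle. Multiply the negative entries of the list by the one positive factor that makes the total zero; this factor is continuous in $x$. The partial sums of the new list define a function $f$ on the vertices of the cycle. Its differences have the same signs as $s_x$ on the sides of the cycle. Define $s_x(oa)=f(a)-f(o)$ on the diagonals. ∎

## 5. Construction of the configuration

Let $F$ be the real vector space with a basis vector $\xi_a$ for each vertex $a$ of $\Delta$. We identify the arc $ab$ with $\xi_b-\xi_a$. The arcs of a triangle $\tau$ span a plane $L_\tau$. Let $D\subset F$ be spanned by the vectors $u+w$, where $(u,w)$ runs over the marked pairs. These vectors are independent. A bar denotes the image in $F/D$.

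**Proposition 4.** *The space $(L_\tau+L_{\tau'})\cap D$ is zero unless $\tau$ and $\tau'$ contain the two arcs $u,w$ of a marked pair, in which case it is spanned by $u+w$. Each $\bar L_\tau$ is a plane. For $\tau\ne\tau'$, the intersection $\bar L_\tau\cap\bar L_{\tau'}$ is zero, or is spanned by a common edge, or is spanned by $\bar u=-\bar w$ for a marked pair as above.*

*Proof.* Suppose $p\in L_\tau$, $q\in L_{\tau'}$, and $p+q$ is a nonzero element of $D$. Then $\tau\cup\tau'$ contains all four ends of every marked pair that occurs in $p+q$. By (P2), a triangle meets at most one marked arc, and triangles meeting different marked arcs are disjoint. So only one pair $(u,w)$ occurs and, up to exchanging $u$ and $w$, we have $p=\lambda u$ and $q=\lambda w$. The remaining statements follow. ∎

Let $V=H\oplus\mathbb R$ with $H=\mathbb R^k$, and let $h:V\to\mathbb R$ be the last coordinate. Fix norms on $V$ and $F/D$. We make four choices, in this order.

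1. A linear map $\rho_0:F\to H$ that vanishes on $D$ and induces an injection on every $\bar L_\tau+\bar L_{\tau'}$. A generic map vanishing on $D$ will do, because these spaces have dimension at most 4. **This is the only use of the hypothesis $k\ge4$.** The planes $\rho_0L_\tau$ are then distinct.

2. Forms $a_1,\dots,a_r\in V^*$ such that any $k+1$ are independent, any $k$ are independent on $H$, and none vanishes identically on a plane $\rho_0L_\tau$. For a $k$-subset $B\subset\{1,\dots,r\}$, let $A_B$ be the vector with $h(A_B)=1$ on which $a_i$ vanishes for all $i\in B$.

3. A linear map $\rho_1:F\to V$ with $\rho_1(u+w)=A_B$ for every marked pair $(u,w)$ with label $B$. Put $\rho_\varepsilon=\rho_0+\varepsilon\rho_1$, so that
$$
\rho_\varepsilon u+\rho_\varepsilon w=\varepsilon A_B. \tag{2}
$$

4. For each triangle $\tau$, a basis of the annihilator of the plane $\rho_\varepsilon L_\tau$. For each marked pair, a basis of the annihilator of the plane $\langle\rho_\varepsilon u,A_B\rangle$. We call these bases *groups*; each has $k-1$ forms. We choose them generically at $\varepsilon=0$ and extend them continuously to small $\varepsilon$.

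Let $E'$ be the family consisting of the $a_i$ and the forms in all the groups. It depends on $\varepsilon$.

**Proposition 5.** *There is a constant $C_0$ such that, for all small $\varepsilon$, every line of $E'$ either is one of the planes $\rho_\varepsilon L_\tau$ or contains a vector $b$ with $h(b)=1$ and $|b|\le C_0$.*

*Proof.* Let $S$ consist of $k-1$ members of $E'$, and suppose that $S$ is not the group of a triangle. We claim that at $\varepsilon=0$ the restrictions of these forms to $H$ are independent.

Each restriction is a generic vector in a subspace of $H^*$. For a form in the group of $\tau$, this subspace is the annihilator of $\rho_0L_\tau$, of dimension $k-2$. For a form in the group of a marked pair, it is the annihilator of $\rho_0u$, of dimension $k-1$. For $a_i$ we take the span of its restriction.

By Rado's theorem [R], generic vectors from given subspaces are independent if any $j$ of the subspaces have a sum of dimension at least $j$. This condition holds for a subset of $S$ consisting only of forms $a_i$. It holds for a subset of the group of a single triangle, because such a subset has at most $k-2$ members. For any other subset the sum has dimension at least $k-1$, by choices 1 and 2. This proves the claim.

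So at $\varepsilon=0$ the common kernel of $S$ is a plane not contained in $H$. There are finitely many sets $S$, and every line is cut out by $k-1$ forms. The proposition follows by continuity. ∎

Now let $e_1,\dots,e_r$ be the standard basis of $\mathbb R^r$, and define $\pi:\mathbb R^r\to V^*$ by $\pi(e_i)=a_i$. For each $(k+1)$-subset $T$, the map $\pi$ carries $U_T=\langle e_i:i\in T\rangle$ isomorphically onto $V^*$. Lift to $U_T$ all the groups that come from $\Delta_T$. Let $E_T$ consist of these lifts and the $e_i$ with $i\in T$.

**Definition.** $M$ is the oriented matroid of the family $E\subset\mathbb R^r$ consisting of $e_1,\dots,e_r$ and all the lifts. Here $\varepsilon>0$ is small enough for Propositions 5 and 6.

Thus $\pi(E)=E'$, and the oriented matroid of $E'$ is a quotient of $M$ of rank $k+1$.

## 6. Bending a hyperplane

We now bend the hyperplane $H$ so that it induces the signings of Proposition 3(b).

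**Proposition 6.** *For all small $\varepsilon>0$ there are localizations $\sigma_x$ of $E'$, depending continuously on $x\in|K|$, such that $\sigma_x(\rho_\varepsilon p)=\operatorname{sign}s_x(p)$ for every arc $p$ of $\Delta$.*

By (P1), each $\rho_\varepsilon p$ lies on two distinct lines of $E'$, so it is a vertex.

*Proof.* The six arcs of a triangle $\tau$ divide $L_\tau$ into six sectors. Extend $s_x$ linearly to each sector. This defines an odd, positively homogeneous function $s_x$ on $\Lambda=\bigcup_\tau L_\tau$. Around the six arcs of a triangle, the signs of a signing read cyclically
$$
({+}{+}{+}{-}{-}{-}),\qquad(0{+}{+}0{-}{-}),\qquad\text{or}\qquad(000000).
$$
So on each $L_\tau$, the sign of $s_x$ is the sign of a linear function.

Put $g=s_x-h\circ\rho_1$ on $\Lambda$. For a marked pair we have $g(u)+g(w)=\frac12+\frac12-h(A_B)=0$. By Proposition 4, $g$ therefore descends to a continuous piecewise linear function on the union of the planes $\bar L_\tau$. Since $|K|$ is compact, there is a constant $C_1$, independent of $x$, with
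$$
|g(p)-g(q)|\le C_1|\bar p-\bar q|\qquad(p,q\in\Lambda).
$$

Next, there is $c>0$ such that for all small $\varepsilon$,
$$
|\rho_\varepsilon z|\ge c|\bar z|\qquad(z\in L_\tau+L_{\tau'}).
$$
If $L_\tau+L_{\tau'}$ meets $D$ trivially, this follows from choice 1. Otherwise write $z=z'+\lambda(u+w)$, with $z'$ in a fixed complement of $u+w$. By (2), $\rho_\varepsilon z\equiv\rho_\varepsilon z'$ modulo $A_B$. Since $A_B\notin H$, the map $\rho_0$ is still injective on the complement when taken modulo $A_B$. The inequality follows.

Hence $|g(p)-g(q)|\le C|\rho_\varepsilon p-\rho_\varepsilon q|$ on $\Lambda$, where $C=C_1/c$ depends on neither $x$ nor $\varepsilon$. We extend $g$ to $V$ by McShane's formula
$$
\psi(v)=\inf_{p\in\Lambda}\bigl(g(p)+2C|v-\rho_\varepsilon p|\bigr).
$$
The function $\psi$ is positively homogeneous and $2C$-Lipschitz, and $\psi(\rho_\varepsilon p)=g(p)$. It is continuous in $x$, because the infimum may be restricted to the compact set where $|\rho_\varepsilon p|\le4|v|$. Define
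$$
\Phi_x(v)=h(v)+\tfrac\varepsilon2\bigl(\psi(v)-\psi(-v)\bigr).
$$
This function is odd and positively homogeneous, and
$$
\Phi_x(\rho_\varepsilon p)=\varepsilon h(\rho_1p)+\varepsilon g(p)=\varepsilon s_x(p)\qquad(p\in\Lambda).
$$

Let $\sigma_x$ be the sign of $\Phi_x$ on the vertices. On a line $\rho_\varepsilon L_\tau$ it is the sign of a linear function, by the first paragraph. Any other line contains a vector $b$ as in Proposition 5. For every $v$, the function $\lambda\mapsto\Phi_x(v+\lambda b)$ increases at rate at least $1-2\varepsilon CC_0$, which is positive for small $\varepsilon$. So in that two-dimensional space $\Phi_x$ vanishes exactly on a one-dimensional subspace and has opposite signs on its two sides. Thus $\sigma_x$ is a localization. ∎

## 7. Proof of the theorem

Let $\chi\in\widetilde\Gamma(k,M)$. For each $T$, identify $U_T$ with $V^*$ by $\pi$. Proposition 1 gives a localization $\sigma_T$ of $E_T$. For an arc $p$ of $\Delta_T$, put
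$$
s_\chi(p)=\sigma_T(\rho_\varepsilon p).
$$
The planes $\rho_\varepsilon L_\tau$ with $\tau\subset\Delta_T$ are lines of $E_T$, and the $\rho_\varepsilon p$ are vertices of $E_T$ by (P1). So $s_\chi$ is a signing of $\Delta$. The map $\chi\mapsto s_\chi$ preserves the order on signs.

Let $\mathcal C$ be the set of $\chi$ such that $s_\chi$ is positive on the forward arcs of all locks.

**$\mathcal C$ is a union of components.** It is clearly closed upward. Suppose $\chi$ lies below an element of $\mathcal C$. Then $s_\chi$ is nonnegative on all forward arcs. By Proposition 2, on each lock it is either positive on all forward arcs or zero. Call the lock *alive* or *dead* accordingly.

Consider a lock in $\Delta_T$ and its marked pair $(u,w)$ with label $B\subset T$. The three vertices $\rho_\varepsilon u$, $\rho_\varepsilon w$ and $A_B$ lie on one line of $E_T$. By (2), $\sigma_T(A_B)$ is positive if the lock is alive and zero if it is dead. But $\sigma_T(A_B)=\pm\chi(e_i:i\in B)$. So for every $k$-subset $B\subset T$,
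$$
\text{the lock is dead}\iff\chi(e_i:i\in B)=0.
$$

Any two $(k+1)$-subsets of $\{1,\dots,r\}$ are joined by a sequence in which consecutive terms share a $k$-subset. Hence if one lock is dead, all locks are dead, and $\chi$ vanishes on all $k$-subsets of $\{e_1,\dots,e_r\}$. This is impossible, because these elements span $M$ and therefore span each of its quotients. So all locks are alive, and $\chi\in\mathcal C$.

Since $\mathcal C$ is disjoint from $-\mathcal C$, it maps isomorphically onto a union of components of $\Gamma(k,M)$.

**$\mathcal C$ contains no linear quotient.** If $\chi$ is linear, then $\sigma_T$ is the sign of a linear function on $V$. The forward arcs $(a,a+1)$ of a lock sum to zero in $F$. So $s_\chi$ cannot be positive on all of them.

**$K$ is a homotopy retract of $\mathcal C$.** By Proposition 3(a), the rule $\chi\mapsto I(s_\chi)$ defines an order-preserving map $I$ from $\mathcal C$ to the poset of nonempty simplices of $K$.

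In the other direction, the nonzero localization $\sigma_x$ of Proposition 6 defines a rank $k$ quotient of the oriented matroid of $E'$, and hence of $M$. Let $\chi_x$ be its chirotope. Then $s_{\chi_x}=\operatorname{sign}s_x$, so $x\mapsto\chi_x$ is a continuous map $|K|\to\mathcal C$.

By Proposition 3(b), its composite with $I$ is pointwise below the map that sends $x$ to the smallest simplex containing it. The latter is McCord's weak equivalence for the poset of simplices of $K$. Lift $x\mapsto\chi_x$, up to homotopy, to the order complex of $\mathcal C$. The composite of this lift with the simplicial map induced by $I$ is homotopic to the identity of $|K|$. Extending the retraction by a constant on the other components of $\Gamma(k,M)$ completes the proof. ∎

*Proof of Corollary 1.* Take $k=r-1$, so that $\pi$ is an isomorphism. The extension space maps to $\widetilde\Gamma(k,M)$, preserving order, and $x\mapsto\chi_x$ factors through it as $x\mapsto\sigma_x$. So the inverse image of $\mathcal C$ is a union of components having $K$ as a homotopy retract. It omits the linear localizations. ∎

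*Proof of Corollary 2.* Take $r=5$ in Corollary 1. The matroid $M$ has no coloop, since the $a_i$ span $V^*$ and so do the remaining forms. If $M$ has $N$ elements, its dual is realized by a family $A$ of $N$ nonzero vectors of rank $N-5$.

By the Bohne–Dress theorem [RZ], the poset of proper zonotopal tilings of the zonotope of $A$ is, up to reversal of order, the extension space of $M$. By the Cayley trick [HRS], it is isomorphic to the poset of proper subdivisions of the Lawrence polytope of $A$. This polytope has $2N$ vertices and dimension $2N-6$. Every subdivision is refined by a triangulation, and two triangulations related by a flip refine a common proper subdivision. So each component of the poset contains a triangulation, and no flip leads out of a component. ∎
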